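\documentclass[11pt,a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\numberwithin{equation}{section}

\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Per}{Per}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fF}{\mathfrak{F}}
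\newcommand{\fh}{\mathfrak{h}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\II}{\mathrm{II}}

\title[The Meeks--P\'erez--Ros bound for CMC foliations]{The Meeks--P\'erez--Ros bound for CMC foliations holds exactly up to dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\emergencystretch=3em

\begin{abstract}
Meeks, P\'erez, and Ros conjectured that the leaves of a codimension one CMC foliation of a complete manifold $M^{n+1}$ with $|\sec_M|\le1$ satisfy $|H|\le1$. We prove the conjecture for $n\le3$ and disprove it for every $n\ge4$. For $n\ne5$ the counterexample is a smooth foliation of hyperbolic space. We also show that, in every dimension, $\Ric_M\ge-nK_0$ implies $|H|\le\sqrt{(1+n/4)K_0}$, and that the order $\sqrt n$ is optimal.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

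Throughout the paper, $M^{n+1}$ is a connected complete Riemannian manifold and $\fF$ is a \emph{CMC foliation} of $M$. This means that $\fF$ is a smooth codimension one foliation whose mean curvature is constant along each leaf, although it may change from one leaf to another. Bounds on the mean curvature are insensitive to Riemannian coverings, so we may fix a unit normal field $N$. We write
\[
h:=-\divg N,\qquad H:=h/n .
\]
With this normalization, horospheres in $\Hy^{n+1}$ have $|H|=1$. The subject of this paper is the following problem of Meeks, P\'erez, and Ros \cite[Conjecture 5.1(2)]{MPR}.

\begin{conjecture}\label{conj}
If $|\sec_M|\le1$, then every CMC foliation of $M^{n+1}$ satisfies $|H|\le1$.
\end{conjecture}

The conjecture is known for $M=\Hy^3$ \cite[Corollary 5.10]{MPR}, and for compact $M$, where a lower Ricci bound suffices \cite{BKO,MPR,SS1}. Sampaio and da Silva proved that CMC foliations of $\R^{n+1}$ are minimal \cite{SS2}. In \cite{SS3} they obtained the best general estimate so far: if $\sec_M\ge-K_0$, then $|H|\le(n+1)\sqrt{K_0}$.

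There has also been recent progress on single stable hypersurfaces. Wang \cite[Section 7]{Wa} found stable tubes around totally geodesic subspaces of $\Hy^{n+1}$ whose mean curvature is unbounded as $n\to\infty$. Gaia, Mazzeo, and Miranda \cite{GMM} constructed stable hypersurfaces with $H>1$ in $\Hy^{n+1}$ for all $n\ge3$. Hong and Zhang \cite{HZ} constructed nonhorospherical stable Killing graphs with $H=1$ for $n\ge4$. In $\Hy^4$ there is rigidity under topological hypotheses \cite{Ho,HZ}. None of these examples comes with a CMC foliation of the whole space.

Our first result improves both the hypothesis and the constant of \cite{SS3}.

\begin{thmA}
If $\Ric_M\ge-nK_0$ with $K_0\ge0$, then every CMC foliation of $M^{n+1}$ satisfies
\[
|H|\le\sqrt{\Big(1+\frac n4\Big)K_0}.
\]
In particular, CMC foliations of complete manifolds with $\Ric_M\ge0$ are minimal.
\end{thmA}

The next two results decide Conjecture~\ref{conj} in every dimension.

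\begin{thmB}
If $n\le3$ and $|\sec_M|\le1$, then every CMC foliation of $M^{n+1}$ satisfies $|H|\le1$.
\end{thmB}

\begin{thmC}
For every $n\ge4$ there are a complete metric on $\R^{n+1}$ with $-1\le\sec<0$ and a smooth CMC foliation of it with $\sup H>1$. If $n\ne5$, the metric can be taken to be the hyperbolic one, and the foliation can be chosen so that also $\sup H\ge\sqrt{n/27}$.
\end{thmC}

\begin{corollary}
Let $\mathcal A(n+1)$ be the supremum of $|H|$ over all CMC foliations of complete $(n+1)$-manifolds with $|\sec|\le1$. Then $\mathcal A(n+1)=1$ if and only if $n\le3$, and for all $n$
\[
\sqrt{n/27}\le\mathcal A(n+1)\le\sqrt{1+n/4}.
\]
\end{corollary}
\begin{proof}
Horospheres give $\mathcal A(n+1)\ge1$. The rest follows from Theorems A, B, and C.
\end{proof}

We do not determine $\mathcal A(n+1)$ exactly for $n\ge4$. We also do not know whether the hyperbolic metric itself gives a counterexample when $n=5$.

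\subsection{Strategy and organization}
Let $d$ be the distance to a leaf on which $h$ is almost maximal. The Riccati equation bounds the divergence of $N-\nabla d$ from below. Integrating against a weight close to $d^{-2}$ gives a substitute for the stability inequality that requires only a Ricci bound (Lemma~\ref{lem:key}). Theorem~A follows by comparing this inequality with the volume growth of $M$, in the manner of Brooks \cite{Br}.

The main case of Theorem~B is $n=3$. By \cite{GMM}, the stability of one leaf cannot suffice there. We use $\mu$-bubbles, as in \cite{Gr,CL2,CL3}, to show that the leaves near the maximum of $h$ are simply connected in a suitable covering and have at least two ends. An argument of Frankel type \cite{Fr} then produces a compact set that separates these ends in the ambient region. Finally, a continuity argument shows that the foliation can never move past that set.

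For $n\ne5$, the foliations in Theorem~C consist of Killing graphs. Those with $H>1$ are asymptotic to the tubes of \cite{Wa}. For $n=5$ we use Epstein hypersurfaces \cite{Ep} of a conformally flat metric of positive scalar curvature with a fractal singular set, and then perturb the ambient metric. The link between $H>1$ and positive scalar curvature at infinity is also the basis of \cite{GMM}.

Section~\ref{sec:prelim} contains the basic inequalities. Sections~\ref{sec:A}, \ref{sec:B}, and \ref{sec:C} prove the three theorems, and two auxiliary lemmas are proved in Appendix~\ref{app}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and identities}
We write $|E|$ for volume or area, $A=-\nabla N$ for the shape operator of the leaves, and $h_L$ for the value of $h$ on a leaf $L$. Leaves are complete. Once a centre is fixed, $r$ is the distance to it, $B_R=\{r<R\}$, and $\zeta_R=\min\{1,(R+1-r)_+\}$. If $\Ric_M\ge-nK$, the Bishop--Gromov inequality gives
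\begin{equation}\label{eq:BG}
|B_R|\le C(n,K)\,R^{n+1}e^{n\sqrt KR}\,|B_1|\qquad(R\ge1).
\end{equation}

Let $t$ be a regular value of $h$. Each component $L$ of $\{h=t\}$ is a properly embedded leaf. The level sets of $h$ move with normal speed $f=1/N(h)$, so the first variation of the mean curvature gives
\begin{equation}\label{eq:jacobi}
\Delta_Lf+\big(|A|^2+\Ric(N,N)\big)f=1 .
\end{equation}

Let $U^{n+1}$ be complete with boundary and $\Ric\ge-nK$, and let $d=\dist(\cdot,\partial U)$. Along normal geodesics,
\begin{equation}\label{eq:riccati}
(-\Delta d)'=|\Hess d|^2+\Ric(\nabla d,\nabla d)\ge(\Delta d)^2/n-nK .
\end{equation}
Suppose that the trace of the shape operator of $\partial U$ for the inner normal is at least $t>n\sqrt K$. Then $d$ is bounded, and
\begin{equation}\label{eq:lap}
\Delta d\le-t-(t^2/n-nK)\,d
\end{equation}
holds in the support sense and in the sense of distributions; see \cite{Ka}.

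The following is a version of the Chern--Heinz argument (compare \cite{BBM}).

\begin{lemma}\label{lem:CH}
If $\Ric_M\ge-nK$ and $t>n\sqrt K$, then every ball of radius $D=D(n,K,t)$ contains a point where $h<t$.
\end{lemma}
\begin{proof}
Fix $\mu\in(n\sqrt K,t)$ and let $\chi=e^{-\mu r}\zeta_R$. If $h\ge t$ on $B_{R+1}$, then
\[
t\int\chi\le\int h\chi=\int N(\chi)\le\mu\int\chi+e^{-\mu R}|B_{R+1}| .
\]
Hence $(t-\mu)e^{-\mu}|B_1|\le e^{-\mu R}|B_{R+1}|$, and \eqref{eq:BG} bounds $R$.
\end{proof}

\subsection{The comparison inequality}

\begin{lemma}\label{lem:key}
Let $U$ be a Riemannian manifold with boundary, $d=\dist(\cdot,\partial U)$, and $N$ a smooth unit vector field that equals the inner normal on $\partial U$. Let $0<\eps\le\delta\le1$, let $Q$ be a function with $|Q|\le\Lambda$, and let $\varphi$ be Lipschitz with compact support. Suppose that, near $\supp\varphi$ in $\{0<d<\delta\}$,
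\[
\divg(N-\nabla d)\ge Qd-\Lambda d^2-\eps
\]
in the sense of distributions. Then
\begin{equation}\label{eq:key}
\int_{\{d<\delta\}}\frac{Q\varphi^2-|\nabla\varphi|^2}{d+\eps}\le C(\Lambda,\delta)\int_{\{d<\delta\}}\Big(1+\frac{\eps}{(d+\eps)^2}\Big)\varphi^2 .
\end{equation}
\end{lemma}
\begin{proof}
The field $Z=N-\nabla d$ vanishes on $\partial U$ and satisfies $\langle Z,\nabla d\rangle=-\frac12|Z|^2$ almost everywhere. Put $\psi(s)=\big((s+\eps)^{-2}-(\delta+\eps)^{-2}\big)_+$ and test with $\varphi^2\psi(d)$. With all integrals taken over $\{d<\delta\}$,
\begin{align*}
\int\varphi^2\psi(d)\,(Qd-\Lambda d^2-\eps)
&\le\int\Big(-\frac12\varphi^2|\psi'(d)|\,|Z|^2+2\psi(d)\,|\varphi|\,|\nabla\varphi|\,|Z|\Big)\\
&\le\int\frac{2\psi(d)^2}{|\psi'(d)|}|\nabla\varphi|^2\le\int\frac{|\nabla\varphi|^2}{d+\eps}.
\end{align*}
For $0\le s\le\delta$ we have $s^2\psi\le1$, $\eps\psi\le\eps(s+\eps)^{-2}$, and
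\[
\Big|s\psi-\frac1{s+\eps}\Big|\le\frac\eps{(s+\eps)^2}+\frac1\delta .
\]
These bounds give \eqref{eq:key}.
\end{proof}

\begin{lemma}[almost stability]\label{lem:stab}
Assume that $|\sec_M|\le K\le1$. Let $L$ be a leaf such that $h\le h_L+\eps$ on $M$, and let $D$ be an open subset of the universal cover $\widetilde L$ on which $|A|\le\Lambda$. If $\eps\le\eps_0(n,\Lambda)$, then
\[
\int_D\Big(|A|^2-nK-\frac{C(n,\Lambda)}{|\log\eps|}\Big)\varphi^2\le\int_D|\nabla\varphi|^2\qquad\text{for all }\varphi\in C_c^\infty(D).
\]
\end{lemma}
\begin{proof}
For some $\delta=\delta(n,\Lambda)$, the normal exponential map immerses $D\times[0,\delta]$ in $M$. Pull back the metric and $N$, and let $d$ be the second coordinate. The slices have metric $(1+O(d))g_L$ and shape operator $A+O(d)$. The identity in \eqref{eq:riccati} therefore gives $-\Delta d\ge h_L+Qd-Cd^2$, where $Q=|A|^2-nK$.

Since $\divg N\ge-h_L-\eps$, Lemma~\ref{lem:key} applies to $\varphi$, extended independently of $d$. Integrating in $d$, we obtain
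\[
\log(1+\delta/\eps)\int_D\big(Q\varphi^2-|\nabla\varphi|^2\big)\le C\int_D\big(\varphi^2+|\nabla\varphi|^2\big).
\]
As $Q$ is bounded, the lemma follows.
\end{proof}

\section{Proof of Theorem A}\label{sec:A}

Suppose that $|h|$ takes a value $a_0>n\sqrt{(1+n/4)K_0}$, and put $\kappa=K_0/a_0^2$. Then $1/n-n\kappa>n^2\kappa/4$. We can therefore fix $\mu>n\sqrt\kappa$ and $t_0\in(n\sqrt\kappa,1)$ such that
\[
q:=t_0^2/n-n\kappa>\mu^2/4 .
\]
Note that $n\kappa\le1$, $q\le1$, and $\mu\le2$. We pass to the universal cover of $M$, so that every properly embedded leaf separates $M$ into two components.

\subsection{Area of parallel hypersurfaces}
We use the relative isoperimetric inequality \cite{Bu}, \cite[Theorem 1.1]{MS}: if $\Ric_M\ge-1$, there is $\gamma=\gamma(n)>0$ such that all sets $E$ of finite perimeter satisfy
\begin{equation}\label{eq:iso}
\Per(E;B_1)\ge\gamma\,|B_1|^{\frac1{n+1}}\min\{|B_1\cap E|,|B_1\setminus E|\}^{\frac n{n+1}} .
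\end{equation}

\begin{lemma}\label{lem:area}
Let $\Ric_M\ge-n\kappa$, and let $L$ be a properly embedded leaf with $h_L\ge t_0$. Centre all balls at a point of $L$, and assume that $|h|\le2$ on $B_{R+2}$ for some $R\ge1$. Let $U$ be the closed side of $L$ into which $N$ points, $d=\dist(\cdot,L)$, and $\Gamma_s=U\cap\{d=s\}$. There are $c_1>0$ and $\delta\in(0,1]$, depending only on $n$, such that for almost every $s\in(0,\delta)$
\[
|\Gamma_s\cap B_{R+1}|\le4|B_{R+2}|,\qquad|\Gamma_s\cap B_1|\ge c_1|B_1| .
\]
\end{lemma}
\begin{proof}
Let $1\le\rho\le R+1$. The divergence theorem gives
\[
\int_L\zeta_\rho=\int_U\big(h\zeta_\rho-N(\zeta_\rho)\big)\le3|B_{\rho+1}| .
\]
By \eqref{eq:lap}, $\Delta d\le0$ in $U$. Testing this with $\zeta_\rho$ times a Lipschitz approximation of the indicator of $\{d<s\}$, we get, for almost every $s$,
\[
|\Gamma_s\cap B_\rho|\le\int_L\zeta_\rho+\int_U|\nabla\zeta_\rho|\le4|B_{\rho+1}| .
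\]

Next let $E$ be either side of $L$, and put $v(\rho)=|E\cap B_\rho|>0$. For almost every $\rho\le1$, the divergence theorem for $N$ on $E\cap B_\rho$ gives $|L\cap B_\rho|\le v'+2v$. Thus $\Per(E\cap B_\rho)\le2v'+2v$. If $v(1)/|B_1|$ is smaller than a dimensional constant, \eqref{eq:iso} yields $v'\ge\frac\gamma4|B_1|^{1/(n+1)}v^{n/(n+1)}$, which we integrate. In either case, $v(1)\ge c_0(n)|B_1|$.

The set $U_s=U\cap\{d>s\}$ therefore satisfies
\[
|B_1\setminus U_s|\ge c_0|B_1|,\qquad|B_1\cap U_s|\ge c_0|B_1|-4s|B_2| .
\]
For $s<\delta(n)$, the lower bound follows from \eqref{eq:BG} and \eqref{eq:iso} applied to $U_s$.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem A]
Let $D=D(n,\kappa,t_0)$ be given by Lemma~\ref{lem:CH}. By \eqref{eq:BG} we can fix $R\ge1$, depending only on $n,\kappa,\mu,q$, such that all balls in manifolds with $\Ric\ge-n\kappa$ satisfy
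\[
16e^{-\mu R}|B_{R+2}|\le c_2|B_1|,\qquad c_2:=\tfrac12\big(q-\mu^2/4\big)e^{-\mu}c_1 .
\]
Let $\eps>0$ satisfy $\eps<1-t_0$, $2\eps<\delta$, and $1/\eps>D+R+2$.

\medskip\noindent\textit{Step 1: Choice of a leaf.}
There is a point $x$ with $a:=|h(x)|\ge a_0$ such that $|h|\le(1+\eps)a$ on the ball of radius $1/(\eps a)$ about $x$. Otherwise we could construct a Cauchy sequence along which $|h|$ grows geometrically. After rescaling the metric and possibly reversing $N$, we have
\[
\Ric_M\ge-n\kappa,\qquad h(x)=1,\qquad|h|\le1+\eps\ \text{ on }B_{1/\eps}(x).
\]
By Lemma~\ref{lem:CH}, $h$ takes every value in $[t_0,1]$ on $B_D(x)$. Sard's theorem then provides a properly embedded leaf $L$ with $h_L\in(1-\eps,1)$ that passes through a point $p\in B_D(x)$. From now on we centre all balls at $p$ and use the notation of Lemma~\ref{lem:area}. By \eqref{eq:lap},
\[
\divg(N-\nabla d)\ge qd-2\eps\qquad\text{on }U\cap B_{R+2}.
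\]

\medskip\noindent\textit{Step 2: The test function.}
Let $\varphi=e^{-\mu r/2}\zeta_R$. The function $q\varphi^2-|\nabla\varphi|^2$ is at least $(q-\mu^2/4)e^{-\mu r}$ on $B_R$, and at least $-4e^{-\mu R}$ on $B_{R+1}\setminus B_R$. Lemma~\ref{lem:area} gives, for almost every $s\in(0,\delta)$,
\[
\int_{\Gamma_s}\big(q\varphi^2-|\nabla\varphi|^2\big)\ge c_2|B_1|,\qquad\int_{\Gamma_s}\varphi^2\le4|B_{R+2}| .
\]
Apply Lemma~\ref{lem:key} with $2\eps$ in place of $\eps$. By the coarea formula,
\[
c_2\log\Big(1+\frac\delta{2\eps}\Big)\le C(n)\frac{|B_{R+2}|}{|B_1|}\le C(n,R).
\]
This is false for small $\eps$.
\end{proof}

\section{Proof of Theorem B}\label{sec:B}

In this section $n\le3$ and $|\sec_M|\le1$. By Theorem~A, $h$ is bounded. Reversing $N$ if necessary, we assume for a contradiction that $h^*:=\sup h>n$.

\subsection{Leaves of almost maximal mean curvature}

\begin{lemma}\label{lem:curv}
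$|A|$ is bounded on $M$.
\end{lemma}
\begin{proof}
For $n=1$ we have $|A|=|h|$. For $n=2,3$ we use the standard blow-up argument (see \cite{RST}). If $|A|$ is unbounded, there are points $x_j$ on leaves $L_j$ such that $a_j=|A|(x_j)\to\infty$ and $|A|\le2a_j$ on the intrinsic ball of radius $j/a_j$ about $x_j$.

Rescale distances by $a_j$ and lift by $\exp_{x_j}$. In harmonic coordinates the ambient metrics converge to the Euclidean one in $C^{1,\alpha}_{\rm loc}$, and $\sup|h|\to0$. By Schauder estimates, a subsequence of the pointed immersions $\widetilde L_j$ converges in $C^2_{\rm loc}$ to a complete two-sided minimal immersion in $\R^{n+1}$ with $|A|=1$ at the base point. Lemma~\ref{lem:stab}, with $K\to0$ and $\eps\to0$, shows that the limit is stable. But such immersions are flat for $n=2$ \cite{FCS} and for $n=3$ \cite{CL1}.
\end{proof}

The leaves thus have uniformly bounded sectional curvature. We have $|A|^2-n\ge(h^2-n^2)/n$, and the Gauss equation gives
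\[
|A|^2-n+\tfrac12\Scal_L\ge\frac{n+1}{2n}(h^2-n^2).
\]
By Lemma~\ref{lem:stab}, there are $t_0\in(n,h^*)$ and $c>0$ such that the universal cover $\Sigma$ of every leaf with $h>t_0$ satisfies
\begin{equation}\label{eq:spec}
\lambda_1(-\Delta_\Sigma)\ge c,\qquad\lambda_1\big(-\Delta_\Sigma+\tfrac12\Scal_\Sigma\big)\ge c .
\end{equation}
The first inequality forces $\Sigma$ to have infinite volume, and it is impossible if $n=1$. If $n=2$, the second inequality forces $\Sigma$ to be compact \cite{SY}. This proves Theorem~B for $n\le2$.

From now on $n=3$. The following lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:three}
Let $\Sigma^3$ be complete and simply connected, with $|\sec_\Sigma|\le\Lambda$, and assume \eqref{eq:spec}. Then:
\begin{enumerate}
\item[\textup{(a)}] every loop in a ball $B_\rho$ is contractible in $B_{\rho+C}$, where $C=C(c)$;
\item[\textup{(b)}] some embedded $2$-sphere separates $\Sigma$ into two unbounded components;
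\item[\textup{(c)}] every unbounded component of the complement of a compact set has infinite volume.
\end{enumerate}
\end{lemma}

Let $X$ be the universal cover of a component of $\{h>t_0\}$, with the lifted foliation.

\begin{lemma}\label{lem:nov}
The leaves in $X$ are simply connected, and there are no closed transversals in $X$. Consequently each leaf meets each foliation chart in at most one plaque, and is properly embedded.
\end{lemma}
\begin{proof}
We use Novikov's criterion \cite[\S6]{No}; see also \cite[\S9.2]{CC}. It states that a smooth, transversely oriented codimension one foliation has a vanishing cycle if it has a null-homotopic closed transversal or a leaf that is not $\pi_1$-injective. Its proof takes place on a disc in general position, and does not require the ambient manifold to be compact or three-dimensional. A vanishing cycle is a family of leafwise loops $\gamma_s\subset L_s$, $0\le s\le1$, moving transversally to the foliation, such that $\gamma_s$ is contractible in $L_s$ exactly when $s>0$.

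Suppose that such a family exists. The loops have bounded length. For $s>0$, lift $\gamma_s$ to a loop in $\widetilde L_s$ based at $p_s$. By Lemma~\ref{lem:three}(a), the lift is contractible in $B_R(p_s)$, with $R$ independent of $s$.

Balls of a fixed radius about $p_s$ project into a fixed compact subset of $M$, which is covered by finitely many foliation charts. Hence, along a sequence $s\to0$, the pointed manifolds $(\widetilde L_s,p_s)$ converge smoothly to a covering $\widehat L$ of $L_0$. The lifted loops converge to a closed lift of $\gamma_0$. The contractions lie in $B_R(p_s)$, so they can be transferred to $\widehat L$ for small $s$. Thus $\gamma_0$ is contractible in $L_0$, a contradiction.
\end{proof}

By Lemma~\ref{lem:CH}, $\{h>t_0\}\ne M$, so $h$ is not constant on $X$. Choose a regular value $t\in(t_0,\sup_Xh)$ of $h$, and let $U$ be the closure of a component of $\{h>t\}$ in $X$. It is a complete manifold with nonempty boundary, and it is a union of leaves.

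The field $N$ points into $U$ along $\partial U$. Indeed, if $N(h)<0$ on a boundary leaf, then by \eqref{eq:jacobi} the positive function $-1/N(h)$ has Laplacian at most $-1$. This contradicts the Omori--Yau principle, since the leaf has bounded curvature.

\subsection{A compact separating set}
Fix a leaf $L_0\subset\partial U$ and a sphere $S\subset L_0$ as in Lemma~\ref{lem:three}(b). Let $\Sigma_+$ be the closure of one side of $S$ in $L_0$, and let $\Sigma_-$ be the closure of $\partial U\setminus\Sigma_+$.

\begin{lemma}\label{lem:sep}
There are closed sets $U_\pm\supset\Sigma_\pm$ such that $U=U_+\cup U_-$ and $K:=U_+\cap U_-$ is compact.
\end{lemma}
\begin{proof}
Attach to $U$ a collar $\partial U\times[-\delta,0]$, with the metric pulled back by the normal exponential map into $M$. For small $\delta$, Lemma~\ref{lem:curv} shows that the result is a complete manifold $\widehat U$ with $|\sec|\le1$, whose boundary has trace of the shape operator at least some $t'>3$. Hence $\dist(\cdot,\partial\widehat U)\le\varrho$ for some $\varrho$.

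Let $d_\pm$ be the distance in $\widehat U$ to $\widehat\Sigma_\pm=\Sigma_\pm\times\{-\delta\}$. A path of length less than $2\delta$ from $\widehat\Sigma_+$ to $\widehat\Sigma_-$ stays in the collar, so its projection to $\partial U$ meets $S$. Therefore
\begin{equation}\label{eq:gap}
\text{far from $S$, paths from $\widehat\Sigma_+$ to $\widehat\Sigma_-$ have length at least $2\delta$.}
\end{equation}

Put $U_\pm=U\cap\{d_\pm\le d_\mp\}$, and suppose that $K$ is unbounded. Fix $\beta\in(0,\frac12)$ with $4\beta\varrho<1$, and let
\[
F=d_++d_-+\beta(d_+-d_-)^2 .
\]
Where $d_++d_-\le2\varrho$, the partial derivatives $F_\pm=1\pm2\beta(d_+-d_-)$ are positive. Fix a small $\theta>0$, and then choose $x\in K$ very far from $S$. Let $r=\dist(x,\cdot)$, and let $y$ minimize $F+\theta r^2$ on $\widehat U$. Since $F(x)\le2\varrho$, at $y$ we have $d_++d_-\le2\varrho$ and $\theta r^2\le2\varrho$. In particular $y$ is far from $S$.

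Suppose that $d_+-d_-\ge\delta$ at $y$. Moving along a shortest path towards $\widehat\Sigma_+$ decreases $F$ at rate at least $F_+-F_-\ge4\beta\delta$. It increases $\theta r^2$ at rate at most $\sqrt{8\varrho\theta}$. For small $\theta$ this contradicts minimality. By symmetry, $|d_+-d_-|<\delta$ at $y$.

By \eqref{eq:gap}, it follows that $d_\pm(y)>\delta/2$ and that a shortest path from $y$ to $\widehat\Sigma_\pm$ avoids $\widehat\Sigma_\mp$. Such a path is thus a geodesic normal to the boundary, and \eqref{eq:riccati} gives $\Delta d_\pm\le-3$ at $y$ in the support sense. The part of a shortest path from $x$ to $y$ within distance $\delta/2$ of $y$ is also a geodesic. Hence $\Delta r^2\le C(1+r)$ at $y$ in the support sense, with $C=C(\delta)$. At the minimum we conclude that
\[
0\le-3(F_++F_-)+8\beta+C\theta\big(1+r(y)\big)\le-2+C'\sqrt\theta ,
\]
with $C'=C'(\delta,\varrho)$. This is false for small $\theta$.
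\end{proof}

\subsection{Conclusion of the proof}
Call a leaf $L\subset U$ \emph{essential} if both $L\cap U_+$ and $L\cap U_-$ are unbounded. The leaf $L_0$ is essential. Put $K_R=\{x\in U:\dist(x,K)\le R\}$.

\begin{proof}[Proof of Theorem B]
\textit{Step 1: The union of the essential leaves is open in $U$.}
By Lemma~\ref{lem:nov}, $|L\cap K_1|\le C_1$ for a constant independent of $L$. Suppose that $L\cap U_+$ is bounded. Test the first inequality of \eqref{eq:spec} with the function equal to $\min\{1,\dist(\cdot,K)\}$ on $L\cap U_+$ and to zero elsewhere on $L$. This gives
\[
|L\cap U_+|\le C_0:=(1+1/c)\,C_1 .
\]
If instead $L\cap U_+$ is unbounded, then $(L\cap U_+)\setminus K$ has infinite volume by Lemma~\ref{lem:three}(c). The same holds for $U_-$.

Thus $L$ is essential if and only if both sets $(L\cap U_\pm)\setminus K$ have volume greater than $C_0$. This condition is open, because compact subsets of a simply connected leaf have foliated product neighbourhoods.

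\medskip\noindent\textit{Step 2: Every sequence $L_i$ of essential leaves accumulates at a point of an essential leaf.}
Each $L_i$ has at most one plaque in each chart. A subsequence therefore converges, in the local Hausdorff sense, to a locally finite union $\mathcal L$ of leaves.

Given $R>0$, each $L_i$ contains a path in $K_R$ that joins points of $U_+$ and $U_-$ at distance $R$ from $K$. A Hausdorff limit of these paths is connected, so it lies in a single leaf of $\mathcal L$, and this leaf meets $K$. Only finitely many leaves of $\mathcal L$ meet $K$. One of them therefore occurs for arbitrarily large $R$, and it is essential.

\medskip\noindent\textit{Step 3: The contradiction.}
Write $L<L'$ if a positively oriented transversal runs from $L$ to $L'$. This relation is transitive, and $L<L$ never holds, since there are no closed transversals. The union $\mathcal P(L')$ of the leaves $L<L'$ is open.

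Since $N$ points into $U$, Step~1 shows that for every essential $L$ there is an essential $L'>L$. So the sets $\mathcal P(L')$, with $L'$ essential, cover the essential leaves. Take a countable subcover $\mathcal P_1,\mathcal P_2,\dots$. If no finite subfamily were a cover, there would be essential leaves $L_i$ disjoint from $\mathcal P_1\cup\dots\cup\mathcal P_i$, contrary to Step~2.

Hence finitely many sets $\mathcal P(L'_1),\dots,\mathcal P(L'_m)$, with each $L'_i$ essential, cover all essential leaves. For each $i$ there is then $j$ with $L'_i<L'_j$. This produces a cycle for the relation $<$, which is impossible.
\end{proof}

\section{Proof of Theorem C}\label{sec:C}

\subsection{Foliations of hyperbolic space}
Let $n=k+m$. In Fermi coordinates about a totally geodesic $\Hy^k$, the metric of $\Hy^{n+1}$ is
\[
d\rho^2+\sinh^2\!\rho\;g_{\mathbb S^m}+\cosh^2\!\rho\,\big(db^2+e^{2b}|dx|^2\big),\qquad b\in\R,\quad x\in\R^{k-1}.
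\]
Put $P(\rho)=k\tanh\rho+m\coth\rho$. The graph $b=u(\rho)$ has unit normal
\[
N=-w\,\partial_\rho+\frac{\sqrt{1-w^2}}{\cosh\rho}\,\partial_b,\qquad\text{where}\quad u'=\frac{w}{\cosh\rho\,\sqrt{1-w^2}} .
\]
Computing $\divg N$, we see that the graph has mean curvature $t/n$ exactly when
\begin{equation}\label{eq:ode}
w'=t-Pw+\frac{k-1}{\cosh\rho}\sqrt{1-w^2}.
\end{equation}

\begin{proposition}\label{prop:ode}
Let $P$ be decreasing on $(0,a_1]$, and put $t_1=P(a_1)$. Assume one of the following:
\begin{enumerate}
\item[\textup{(i)}] $k\ge3$, $m\ge2$, and some $\lambda>0$ satisfies
\begin{equation}\label{eq:param}
\lambda\sinh a_1\ge1,\qquad2\lambda+\frac{m\coth^2a_1-k}{2\lambda}\le k-1;
\end{equation}
\item[\textup{(ii)}] $k=m=2$ and $a_1$ is sufficiently large.
\end{enumerate}
Then there is a smooth submersion of $\Hy^{n+1}$ onto $(0,t_1)$ whose fibre over $t$ is diffeomorphic to $\R^n$ and has constant mean curvature $t/n$.
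\end{proposition}
\begin{proof}
\textit{Step 1: The profiles.}
The substitution $w=\rho W(\tau)$, $\tau=\rho^2$, turns \eqref{eq:ode} into
\[
2\tau W'+(m+1)W=t+k-1+\tau F(\tau,W)
\]
with $F$ analytic. This Briot--Bouquet equation has a unique solution that is analytic at $\tau=0$, and the solution depends analytically on $t$. Let $w_t$ be the resulting solution of \eqref{eq:ode}, and let $u_t$ be the corresponding profile with $u_t(0)=0$. Since $u_t$ is even in $\rho$, its graph is smooth across $\{\rho=0\}$.

For $t\in(0,t_1)$, let $a(t)\in(a_1,\infty]$ be the first zero of $P-t$. The right side of \eqref{eq:ode} is positive at $w=0$, and it is negative at $w=1$ as long as $\rho<a(t)$. Hence $w_t$ exists on $[0,a(t))$, and $0<w_t<1$ for $0<\rho<a(t)$. Differentiating \eqref{eq:ode} in $t$ gives a linear equation with source term $1$. It follows that $\partial_tw_t\ge0$, and so $\partial_tu_t\ge0$.

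\medskip\noindent\textit{Step 2: If $a=a(t)$ is finite, then $u_t(\rho)\to\infty$ as $\rho\uparrow a$.}
In case (ii) set $\lambda=1/4$. Write
\[
T=\tanh\rho,\qquad T_a=\tanh a,\qquad\Lambda=\lambda\cosh a,\qquad y=\Lambda(T_a-T).
\]
As $y(0)=\lambda\sinh a>1$, there is $\rho_*\in(0,a)$ with $y(\rho_*)=1$. We claim that $\underline w=(1-y^2)/(1+y^2)$ is a subsolution of \eqref{eq:ode} on $[\rho_*,a)$. Substitution shows that this is equivalent to
\begin{equation}\label{eq:sub}
\frac{-2y'}{1+y^2}+\frac{P-t}{2y}\le\frac{k-1}{\cosh\rho}+\frac{(P+t)\,y}{2}.
\end{equation}
Using $t=P(a)$, we compute
\begin{align*}
0<-2y'&=\frac{2\lambda}{\cosh a}+2(T+T_a)\,y,\\
\frac{P-t}{2y}&=\frac{m/(TT_a)-k}{2\Lambda}=\frac{m\coth^2a-k}{2\lambda\cosh a}+\frac{m\,y}{2T\lambda^2\sinh^2a}.
\end{align*}

In case (i), \eqref{eq:param} also holds with $a$ in place of $a_1$. The left side of \eqref{eq:sub} is therefore at most
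\[
\frac{k-1}{\cosh\rho}+\frac y2\Big(4(T+T_a)+\frac mT\Big).
\]
This proves \eqref{eq:sub}, because $4(T+T_a)\le k(T+T_a)+m/T_a$ when $k\ge3$ and $m\ge2$.

In case (ii), we have $T\ge T_a-1/\Lambda$ on $[\rho_*,a)$, so $\Lambda T^2\ge2$ if $a_1$ is large. Then
\[
-2y'\le\frac1{2\cosh\rho}+4y,\qquad\frac{P-t}{2y}\le\frac{1-T^2}{\Lambda T^2}\le\frac1{2\cosh\rho}.
\]
Since $P+t\ge8$, we again obtain \eqref{eq:sub}.

Now $w_t(\rho_*)>0=\underline w(\rho_*)$, so $w_t\ge\underline w$ on $[\rho_*,a)$. Hence $\sqrt{1-w_t^2}\le2y\le C(a-\rho)$. Thus $u_t'\ge c/(a-\rho)$ near $a$, which proves Step~2.

\medskip\noindent\textit{Step 3: The foliation.}
Fix an increasing diffeomorphism $\beta\colon(0,t_1)\to\R$. For fixed $\rho$, the function $t\mapsto u_t(\rho)+\beta(t)$ is defined on $(0,t_*)$, where $t_*=\min\{t_1,\inf_{(0,\rho]}P\}$, and $t_*=t_1$ if $\rho=0$. It has positive derivative and tends to $-\infty$ as $t\downarrow0$.

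It also tends to $+\infty$ as $t\uparrow t_*$. If $t_*=t_1$, this follows from $u_t\ge0$. If $t_*<t_1$, then $a(t_*)\le\rho$. For every $\rho'<a(t_*)$ we have $u_t(\rho)\ge u_t(\rho')\to u_{t_*}(\rho')$, and the last quantity is arbitrarily large by Step~2.

By the implicit function theorem, the equation $b=u_t(\rho)+\beta(t)$ defines $t$ as a smooth submersion on all of $\Hy^{n+1}$. Its fibres are the graphs above, translated in $b$.
\end{proof}

\begin{proof}[Proof of Theorem C for $n\ne5$]
The foliation of Proposition~\ref{prop:ode} has $\sup H=t_1/n$. The function $P$ is decreasing wherever $m\coth^2\rho>k$, and this holds on $(0,a_1]$ for each of the following choices.

If $n=2m\ge4$, take $k=m$, $\lambda=(k-1)/4$, and $a_1$ large. Then $t_1=n\coth(2a_1)>n$.

If $n=2m+1\ge7$, take $k=m+1$, $\lambda=1$, and $\sinh a_1=1$. Condition \eqref{eq:param} reduces to $m\ge3$, and $t_1=(3m+1)/\sqrt2>n$.

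These two cases prove the assertion for $n\le27$, $n\ne5$. If $n\ge28$, take instead
\[
m=\lceil n/3\rceil,\qquad k=n-m,\qquad\lambda=\frac{k-1}4,\qquad\coth a_1=\frac{k+1}{2\sqrt m}.
\]
The second condition in \eqref{eq:param} is then an equality. The first holds because $m\ge10$ and $k\ge18$ give
\[
\lambda\sinh a_1\ge\lambda\tanh a_1=\frac{(k-1)\sqrt m}{2(k+1)}\ge1 .
\]
Finally, $t_1\ge m\coth a_1=\frac12(k+1)\sqrt m\ge n\sqrt{n/27}>n$.
\end{proof}

\subsection{The case $n=5$}
For a function $\phi$ on an open subset of $\R^5$, let $B$ be the Schouten endomorphism of $\hat g=e^{2\phi}|dx|^2$, and let $J$ be its trace:
\[
B=e^{-2\phi}\Big(-D^2\phi+D\phi\otimes D\phi-\tfrac12|D\phi|^2I\Big),\qquad J=\tr B .
\]
A dot denotes $\partial/\partial x_1$. The following lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:conf}
There are a nonempty closed set $\cC$ contained in a line of $\R^4$, a smooth function $\phi$ on the complement of $\cS=[0,\infty)\times\cC$ in $\R^5$, and a constant $c>0$ with the following properties, where $d=\dist(\cdot,\cS)$:
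\begin{enumerate}
\item[\textup{(a)}] $e^\phi$ is comparable to $1/d$, $\dot\phi>0$, and for all $j\ge1$
\[
|D^j\phi|\le C_jd^{-j},\qquad|D^j\dot\phi|\le C_jd^{-j}\dot\phi;
\]
\item[\textup{(b)}] $J\ge2c$, and $e^{2\phi}(J-c)$ is nondecreasing in $x_1$.
\end{enumerate}
\end{lemma}

We recall Epstein's construction \cite{Ep,EGM}. In the upper half-space model of $\Hy^6$, let
\[
\mathcal E_\phi(x)=(x,0)+\frac{2}{e^{2\phi}+|D\phi|^2}\,\big(D\phi,\ e^\phi\big).
\]
If $\|B\|<1/2$, this is an immersion with induced metric $\hat g\big((\frac12I-B)^2\cdot,\cdot\big)$. Its unit normal $\nu$ points along the geodesic ray that ends at $x$, and $\nabla\nu=(I+2B)(I-2B)^{-1}$. Adding a constant $s$ to $\phi$ moves $\mathcal E_\phi(x)$ a distance $s$ along this ray. Changing $D\phi(x)$ while keeping $\phi(x)$ fixed moves it along the horosphere centred at $x$.

\begin{proof}[Proof of Theorem C for $n=5$]
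Let $\phi$ be given by Lemma~\ref{lem:conf}, and let $\eps_0>0$ be small. Unless stated otherwise, the constants below do not depend on $\eps_0$. Put
\[
\eps=\eps(t)=\frac{\eps_0}{1+e^t},\qquad\phi_t(x)=\phi(x+te_1)-\tfrac12\log\eps(t),\qquad f=\partial_t\phi_t .
\]
Then $f=\dot\phi+\frac12|\eps'|/\eps>0$, and the Schouten endomorphism of $\phi_t$ is $\eps B$. Here and below $\phi$, $B$, $J$, and $d$ are evaluated at $x+te_1$.

\medskip\noindent\textit{Step 1: A foliation of $\Hy^6$.}
Define $\Phi(x,t)=\mathcal E_{\phi_t}(x)$ on the connected set $\{x+te_1\notin\cS\}$. By the facts just recalled and Lemma~\ref{lem:conf}(a),
\[
\partial_t\Phi=f\nu+Y,\qquad Y\perp\nu,\qquad|Y|\le Ce^{-\phi_t}|Df|\le C\sqrt\eps\,f .
\]
Thus $\Phi$ is a local diffeomorphism. The height of $\Phi(x,t)$ is comparable to $\sqrt\eps\,d$, and its horizontal part is within $C\eps d$ of $x$.

Suppose that $\Phi(x,t)$ stays in a compact set. Then $x$ is bounded, and $d(x+te_1)$ is comparable to $\eps(t)^{-1/2}$. This excludes $t\to-\infty$, where only the first quantity is unbounded. It also excludes $t\to+\infty$, where only the second is. So $\Phi$ is proper, hence a covering map, hence a diffeomorphism onto $\Hy^6$. Let $\fF$ be the foliation by the level sets of $t$, with $N=-\nu$. It has
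\[
h=\tr\big[(I+2\eps B)(I-2\eps B)^{-1}\big]=5+4\eps J+O(\eps^2).
\]

\medskip\noindent\textit{Step 2: Correction of the metric.}
Let $g$ be the hyperbolic metric. Define
\[
\lambda=\frac h{5+4c\eps}=1+\tfrac45\eps(J-c)+\eps^2F(B,\eps),\qquad g'=g+(\lambda^2-1)\,\nu^\flat\otimes\nu^\flat ,
\]
where $F$ is smooth. For small $\eps_0$ we have $1\le\lambda\le1+C\eps$, so $g'$ is complete. The leaves keep their induced metrics, and their second fundamental form $\II$ is divided by $\lambda$. Hence $\fF$ is a CMC foliation for $g'$, with $H=1+\frac45c\,\eps(t)$.

The metric of a leaf $L$ is comparable to $\eps^{-1}d^{-2}|dx|^2$. By Lemma~\ref{lem:conf}(a), $\II=g_L+O(\eps)$ and
\begin{equation}\label{eq:small}
\frac{|\nabla_Lf|}f\le C\eps^{1/2},\quad\frac{|\Hess_Lf|}f\le C\eps,\quad|\nabla_L\lambda|\le C\eps^{3/2},\quad|\Hess_L\lambda|\le C\eps^2 .
\end{equation}
We also have $|\partial_tB|\le Cf$ and $|\eps'|\le2\eps f$. Since $\eps(J-c)=e^{-2\phi_t}\cdot e^{2\phi}(J-c)$, Lemma~\ref{lem:conf}(b) gives
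\[
\partial_t\big[\eps(J-c)\big]\ge-2f\eps(J-c).
\]
Using $f\nu(\lambda)=\partial_t\lambda-Y(\lambda)$, we deduce that
\begin{equation}\label{eq:nulambda}
|\nu(\lambda)|\le C\eps,\qquad\nu(\lambda)+2(\lambda-1)\ge-C\eps^2 .
\end{equation}

\medskip\noindent\textit{Step 3: Curvature.}
In local coordinates that follow the flow of $f\nu$, we have $g=f^2dt^2+g_t$ and $g'=\lambda^2f^2dt^2+g_t$. Let $E_1,E_2$ be orthonormal and tangent to a leaf. The Gauss equation gives
\[
\sec'(E_1,E_2)=-1+(1-\lambda^{-2})\big(\II_{11}\II_{22}-\II_{12}^2\big)\ge-1 .
\]
By the Codazzi equation, the components of the curvature tensor of $g'$ with exactly one normal entry are $O(|\nabla_L\lambda|)=O(\eps^{3/2})$. For the remaining components, use the formula
\[
\sec(E_1,\nu)=-f^{-1}(\partial_t\II)_{11}+(\II^2)_{11}-f^{-1}(\Hess_Lf)_{11}
\]
for $g$, and the same formula for $g'$ with $f$ and $\II$ replaced by $\lambda f$ and $\II/\lambda$. By \eqref{eq:small},
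\begin{align*}
\sec'(E_1,\nu)&=\frac1{\lambda^2}\Big(-1+\frac{(\Hess_Lf)_{11}}f\Big)+\frac{\nu(\lambda)}{\lambda^3}\II_{11}-\frac{(\Hess_L(\lambda f))_{11}}{\lambda f}\\
&=-1+2(\lambda-1)+\nu(\lambda)+O(\eps^2).
\end{align*}
Together with \eqref{eq:nulambda}, this shows that all sectional curvatures of $g'$ lie in $[-1-C\eps_0^{3/2},\,-1+C\eps_0]$. The metric $(1+C\eps_0^{3/2})g'$ therefore has $-1\le\sec<0$, and for it
\[
\sup H=\big(1+\tfrac45c\,\eps_0\big)\big(1+C\eps_0^{3/2}\big)^{-1/2}>1
\]
when $\eps_0$ is small.
\end{proof}

\appendix
\section{Proofs of Lemmas~\ref{lem:three} and~\ref{lem:conf}}\label{app}

\subsection{Proof of Lemma~\ref{lem:three}}
We follow the $\mu$-bubble construction of \cite{Gr,CL2,CL3}. We keep track of a lower bound for the area, because $\Sigma$ is not assumed to have positive injectivity radius. By \eqref{eq:spec} and \cite{FCS}, $\Sigma$ has infinite volume and carries a function $u>0$ with $\Delta u=(\frac12\Scal_\Sigma-c)u$.

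Let $W$ be a closed set with nonempty compact boundary and unbounded complement. Put $\ell_0=4\pi/\sqrt{2c}$ and $\mathcal N=\{0<\dist(\cdot,W)<2\ell_0+5\}$. Choose a smooth function $\varrho$ with $|\varrho-\dist(\cdot,W)|\le1$ and $|\nabla\varrho|\le2$. By Sard's theorem and the coarea formula, there is $\varrho_0\in[\ell_0+2,\ell_0+3]$ such that $\varrho_0$ and $\varrho_0\pm\ell_0$ are regular values and $\int_{\{\varrho=\varrho_0\}}u\le C\int_{\mathcal N}u$. On the band $\{|\varrho-\varrho_0|<\ell_0\}$, the function
\[
\fh=-\sqrt{2c}\,\tan\Big(\frac{\sqrt{2c}}8(\varrho-\varrho_0)\Big)\qquad\text{satisfies}\qquad|\nabla\fh|\le\frac c2+\frac{\fh^2}4 .
\]

Let $D_0=\{\varrho\le\varrho_0\}$, and consider sets $D$ that agree with $D_0$ outside a compact subset of the band. Among them, the functional
\[
\int_{\partial D}u+\int_{D\triangle D_0}|\fh|\,u
\]
has a minimizer $D$ with smooth boundary \cite{CL2}. Comparison with $D_0$ gives
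\begin{equation}\label{eq:bubblearea}
\int_{\partial D}u\le C\int_{\mathcal N}u .
\end{equation}

Let $S$ be a component of $\partial D$, with outer normal $\nu$ and Gauss curvature $K_S$. Put $\omega=\partial_\nu\log u$. The trace of the second fundamental form $A_S$ is $H_S=\fh-\omega$. The second variation, combined with the Gauss equation and the equation for $u$, gives
\[
0\le\int_S\Big[u|\nabla\psi|^2-\psi^2\Delta_Su+u\psi^2\Big(K_S-c-\tfrac12|A_S|^2-\tfrac12\fh^2-\tfrac12\omega^2+|\nabla\fh|\Big)\Big].
\]
Substitute $\psi=u^{-1/2}\chi$. After integration by parts and Young's inequality, the first two terms contribute at most $\frac43\int_S|\nabla\chi|^2$. Since $|A_S|^2\ge H_S^2/2$ and $\fh^2+\omega^2\ge H_S^2/2$, we obtain
\[
\int_S\Big(\frac c2+\frac38H_S^2\Big)\chi^2\le\int_S\Big(\frac43|\nabla\chi|^2+K_S\chi^2\Big).
\]
Taking $\chi=1$ shows that $S$ is a sphere and that $\int_SH_S^2\le32\pi/3$. As $K_S\le\Lambda+H_S^2/4$, the Gauss--Bonnet theorem gives
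\begin{equation}\label{eq:lowerarea}
|S|\ge\frac{4\pi}{3\Lambda}.
\end{equation}
Moreover, a closed surface with $\lambda_1(-\gamma\Delta+K)\ge c/2$ and $0<\gamma<4$ has diameter at most $C(\gamma,c)$ \cite{Xu}. Hence $\operatorname{diam}S\le C(c)$.

Apply this construction to $W=\overline{B_\rho}$, and let $D_\rho$ be the component of $D$ that contains $W$. Then $B_\rho\subset D_\rho\subset B_{\rho+C}$. Since $\partial D_\rho$ consists of spheres, van Kampen's theorem shows that $D_\rho$ is simply connected. This proves (a).

Each boundary sphere separates $\Sigma$, so each component of $\Sigma\setminus D_\rho$ is bounded by exactly one sphere. If (b) fails, then for every $\rho$ exactly one of these components is unbounded. Let $S$ be its boundary. Test the first inequality of \eqref{eq:spec} with a function that equals $1$ on the compact side of $S$ and decreases linearly to zero within distance $1$ of $S$. By Bishop's inequality,
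\[
c\,|B_\rho|\le|\{\dist(\cdot,S)\le1\}|\le C(c,\Lambda).
\]
This contradicts the infinite volume of $\Sigma$ and proves (b).

Finally, let $E$ be a component as in (c). For large $\rho$ it contains an unbounded component $E_\rho$ of $\Sigma\setminus D_\rho$. Repeat the construction with $W=\Sigma\setminus E_\rho$. Now $\partial W$ is a single sphere, so $\mathcal N\subset E_\rho$ has diameter at most $C(c)$. The curvature and the potential are bounded, so the Harnack inequality gives $\sup_{\mathcal N}u\le C\inf_{\mathcal N}u$. By \eqref{eq:bubblearea} and \eqref{eq:lowerarea},
\[
|E\setminus B_\rho|\ge|\mathcal N|\ge c'(c,\Lambda)>0
\]
for all large $\rho$. Hence $|E|=\infty$.\qed

\subsection{Proof of Lemma~\ref{lem:conf}}
Let $0<\alpha\le1/10$, and define $\gamma$ by $\gamma^{1/2-\alpha}=1/2$. Let $\cC\subset\R\subset\R^4$ be the unbounded Cantor set of all sums $\sum_{j\ge j_0}\epsilon_j\gamma^j$, with $j_0\in\mathbb Z$ and $\epsilon_j\in\{0,1\}$. For $x=(x_1,y)\in\R\times\R^4$ put
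\[
\sigma=\dist(y,\cC),\qquad\ell=|x_1|+\sigma .
\]
Then $\sigma\le d\le\ell$, and $d=\sigma$ when $x_1\ge0$. In Steps 1 and 2, the constants $c$ and $C$ do not depend on $\alpha$.

\medskip\noindent\textit{Step 1: Potential estimates.}
The set $\cC$ is Ahlfors regular of dimension $1/2-\alpha$, uniformly in $\alpha$. Hence, for $0<s\le r$,
\[
|\{\sigma\le s\}\cap B_r(y)|\le Cs^{7/2+\alpha}r^{1/2-\alpha},
\]
and the reverse inequality holds, with another constant, when $y\in\cC$. Integrating over the level sets of $\sigma$ gives
\begin{equation}\label{eq:sigma}
\int_{B_r(y)}\sigma^{-7/2}\le\frac C\alpha r^{1/2},\qquad\int_{B_r(y)}\sigma^{-5/2}\le Cr^{3/2},
\end{equation}
and, for $y\in\cC$,
\begin{equation}\label{eq:sigmalow}
\int_{B_r(y)\cap\{\sigma\le\alpha r\}}\sigma^{-7/2}\ge\frac c\alpha r^{1/2}.
\end{equation}

Let $\cG$ be the Newtonian potential on $\R^5$, whose kernel is a multiple of $|x-x'|^{-3}$. Split the integral into the ball $|x'-x|\le d/2$ and the dyadic annuli outside it. By \eqref{eq:sigma},
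\begin{equation}\label{eq:G1}
\cG(d^{-7/2})\le C\alpha^{-1}d^{-3/2},\qquad\cG(d^{-5/2})\le Cd^{-1/2}.
\end{equation}
Suppose next that $0\le v\le d^{-5/2}\ell^{-2}$ and $\int_\R v\,dx_1\le\beta\sigma^{-7/2}$. The first condition always implies the second with $\beta=2$. On $|x'-x|\le\ell/4$ use the first condition and \eqref{eq:G1}. On the dyadic annuli outside this ball use the second condition and \eqref{eq:sigma}. Since $d\le\ell$, we obtain
\begin{equation}\label{eq:G2}
\cG v\le C(1+\beta/\alpha)\,d^{-1/2}\ell^{-2}.
\end{equation}

\medskip\noindent\textit{Step 2: The main term.}
Let $\delta(y)$ be a regularized distance to $\cC$, so that $\delta$ is comparable to $\sigma$ and $|D^j\delta|\le C_j\sigma^{1-j}$ \cite[Chapter VI, \S2]{St}. Define
\[
\rho=\alpha\,\delta^{-7/2}\exp\Big(-\frac\delta{\alpha x_1}\Big)\quad\text{for }x_1>0,\qquad\rho=0\quad\text{for }x_1\le0,\qquad w=\cG\rho .
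\]
Then $\rho$ is smooth off $\cS$, and
\[
0\le\dot\rho\le Cd^{-5/2}\ell^{-2},\qquad\int_\R\dot\rho\,dx_1=\alpha\delta^{-7/2}.
\]
Almost every line in the $x_1$-direction misses $\cS$, so $\dot w=\cG\dot\rho$ by Tonelli's theorem. We claim that
\begin{equation}\label{eq:w}
c\,d^{-3/2}\le w\le Cd^{-3/2},\qquad c_\alpha\,d^{-1/2}\ell^{-2}\le\dot w\le Cd^{-1/2}\ell^{-2},
\end{equation}
where only $c_\alpha>0$ depends on $\alpha$.

The upper bounds follow from \eqref{eq:G1} and \eqref{eq:G2}. For the lower bounds, let $(z,y_0)\in\cS$ be a point nearest to $x$, and integrate over the box $[z+d,z+2d]\times B_d(y_0)$, where $d=d(x)$. On the part of the box where $\sigma\le\alpha d$, the exponential factor is at least $c$. So \eqref{eq:sigmalow} gives the bound for $w$. On the part where $\sigma\ge d/2$, which is a fixed fraction of the box, $\dot\rho\ge c_\alpha d^{-5/2}\ell(x)^{-2}$. This gives the bound for $\dot w$.

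By \eqref{eq:w}, $\dot w/w\le Cd/\ell^2$. On the other hand, $\dot\rho/\rho=\delta/(\alpha x_1^2)\ge c\alpha^{-1}d/\ell^2$ for $x_1>0$. We now fix $\alpha$ so small that
\begin{equation}\label{eq:dom}
\dot\rho\ge2\rho\,\dot w/w .
\end{equation}
From here on, constants may depend on $\alpha$.

\medskip\noindent\textit{Step 3: The conformal factor.}
Let $u=w+\eta\,\cG(w^{7/3})$ and $\phi=\frac23\log u$. By \eqref{eq:w}, we have $w^{7/3}\le Cd^{-7/2}$ and $0\le\partial_1(w^{7/3})\le Cd^{-5/2}\ell^{-2}$. By \eqref{eq:G1} and \eqref{eq:G2}, we can fix $\eta>0$ so small that
\[
w\le u\le2w,\qquad\dot w\le\dot u\le2\dot w .
\]
Direct differentiation gives $|D^j\rho|\le C_jd^{-7/2-j}$ and $|D^j\dot\rho|\le C_jd^{-5/2-j}\ell^{-2}$. Apply interior elliptic estimates on balls of radius $d/2$, first to $w$ and $\dot w$, and then to $u$ and $\dot u$. They give $|D^ju|\le C_jd^{-j}u$ and $|D^j\dot u|\le C_jd^{-j}\dot u$. This proves (a).

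For (b), note that $e^{2\phi}=u^{4/3}$ and $e^{2\phi}J=\frac23V$, where
\[
V=-\frac{\Delta u}u=\frac{\rho+\eta w^{7/3}}u\ge\eta\,2^{-7/3}u^{4/3}.
\]
Thus $J$ has a positive lower bound. Using $\dot u/u\le2\dot w/w$ and \eqref{eq:dom}, we also find
\[
u\dot V\ge\dot\rho-2\rho\frac{\dot w}w+\eta\Big(\frac73-2\Big)w^{4/3}\dot w\ge\frac\eta3w^{4/3}\dot w .
\]
Hence $\dot V\ge c'\,\partial_1(u^{4/3})$ for some $c'>0$. Both assertions in (b) therefore hold for every sufficiently small $c>0$.\qed

\end{document}
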